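\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fb}{\mathfrak b}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\title{Almost every periodic wave of a non-integrable\\ generalized KdV equation is nonlinearly unstable}
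\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study periodic traveling waves of the generalized Korteweg--de Vries equation $u_t+(u_{xx}+f(u))_x=0$ under localized perturbations. For the KdV equation, these waves were recently shown to be nonlinearly stable. We prove that if $f$ is real analytic and is not a polynomial of degree at most three, then every periodic wave outside a proper analytic subset of the three-parameter family is nonlinearly unstable, even modulo phase modulations. There is no restriction on the amplitude, the period, or the spectrum of the wave. The result follows from a criterion which involves only the second and third derivatives of the action of the profile. To prove it, we reduce the spectral problem near the origin to a block matrix, continue the resulting eigenvalue branches globally, and show that two modes of negative Krein signature must resonate with one of positive signature. We also verify the criterion for waves of large period near a stable solitary wave, where the instability occurs despite spectral and linear stability.
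\end{abstract}

\section{Introduction}

Periodic traveling waves have been part of the theory of long water waves since Korteweg and de Vries found the cnoidal solutions of their equation \cite{KdV}. Cnoidal waves are orbitally stable under perturbations with the same period \cite{ABS} or a multiple of it \cite{DK}, and they are spectrally \cite{BD} and linearly \cite{Rod18} stable on the line. The nonlinear problem on the line is harder. A localized perturbation displaces different parts of the wave by different amounts, so distances have to be measured up to a modulation of the phase. For parabolic systems, diffusive spectral stability implies nonlinear stability in this space-modulated sense \cite{JNRZ}; the corresponding dispersive problem is discussed in \cite{Rod15}. For the KdV equation, the question goes back to Benjamin \cite{Ben}, and nonlinear stability was proved recently by Bukieda and de Rijk \cite{BdR}.

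For non-integrable equations the problem has remained largely open, apart from plane waves of gauge-invariant equations; see \cite{BGR,Cou}. The standard example is the generalized KdV equation (gKdV)
\begin{equation}\label{gkdv}
u_t+(u_{xx}+f(u))_x=0.
\end{equation}
Here there are criteria for co-periodic stability \cite{BJK,BMR16}, and the spectrum near the origin is described by Whitham's modulation equations \cite{BJ,JZ}. Both have been worked out in the solitary wave limit \cite{BMR20,BMR21}. Small waves without Benjamin--Feir instability are spectrally stable, and even linearly asymptotically stable \cite{HK,ARS}. In the other direction, Jin, Liao, and Lin \cite{JLL} proved that unstable spectrum causes nonlinear instability in $L^2(\R)$. None of these results decides the nonlinear behavior of a spectrally stable wave on the line.

We show that the KdV stability theorem does not survive the loss of integrability. If $f$ is real analytic and is not a polynomial of degree at most three, then almost every periodic wave of \eqref{gkdv}, of any amplitude, is unstable (Theorem~\ref{th:generic}). Smooth, compactly supported perturbations which are arbitrarily small in any given $H^k$ norm become arbitrarily large in $L^2$, even when each period of the wave may be translated separately.

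Our starting point is an idea of Parker and Sandstede \cite{PS}. For well-separated pulses on a periodic domain, they reduce the eigenvalue problem to one block matrix which contains both the interaction eigenvalues of the pulses and the eigenvalues coming from the essential spectrum. The two kinds have opposite Krein signatures, and the matrix shows that their collisions produce instability. For a periodic gKdV wave there is a similar reduction at each small Floquet exponent, but the two kinds of eigenvalues need not collide. We prove that the \emph{sum of two} eigenvalues of negative signature always collides with an eigenvalue of positive signature. The strength of this collision is measured by a third derivative of the action. For large periods, it is given by the Melnikov integrals $M$ and $M_c$ of \cite{PS}.

That such resonances can destroy linear stability has been known since Cherry's example \cite{Che}, and in plasma physics and fluid mechanics they are called explosive \cite{CRS,CA}. Resonant triads for hyperbolic systems were introduced in \cite{MR} and used to obtain unbounded amplification in \cite{JMR}. The vanishing of resonant coefficients is a classical test for integrability \cite{ZS}, and the three-wave approximation has been justified about constant states, for example in \cite{SW}. The difficulty here is that neither the spectrum nor the eigenfunctions of a wave of arbitrary amplitude are known. We get around this by assuming that the wave is stable, deducing the global shape of its spectrum, and locating an explosive triad by a parity argument.

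The remaining sections are arranged as follows. Section~\ref{sec:background} describes the mechanism, and Section~\ref{sec:setup} gives the setting and hypotheses. The main results are stated in Section~\ref{sec:main}, and their application to waves of large period in Section~\ref{sec:long}. Sections~\ref{sec:proofmain}--\ref{sec:proofgeneric} contain the proofs, and Section~\ref{sec:conclusions} lists some questions which remain.

\section{Background and motivation}\label{sec:background}

Throughout, $f\in C^\infty(\R)$ and $F'=f$. When $f$ is a polynomial of degree at most three, \eqref{gkdv} is linear or is equivalent to the KdV, modified KdV, or Gardner equation, all of which are integrable. The simplest other case is the quartic equation, $f(u)=u^4$. In a frame moving with speed $c$, equation \eqref{gkdv} becomes
\begin{equation}\label{gkdvc}
u_t+(u_{xx}-cu+f(u))_x=0.
\end{equation}

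To motivate what follows, suppose that the linearization about a periodic equilibrium $\phi$ has three modes whose wavenumbers $\xi_j$ and frequencies $\omega_j$ both sum to zero. If the modes have amplitudes $\eps a_j$, then formally, on the time scale $s=\eps t$,
\begin{equation}\label{threewave}
\mathsf e_j\,\partial_s a_j=i\omega_j\overline\Gamma\,\overline{a_k}\,\overline{a_l},\qquad \{j,k,l\}=\{1,2,3\}.
\end{equation}
Here $\mathsf e_j$ is the energy of the $j$th mode and $\Gamma$ is a coupling coefficient. If $\Gamma\ne0$ and the three ratios $\omega_j/\mathsf e_j$ have the same sign, then \eqref{threewave} has solutions proportional to $(1-s)^{-1}$. A packet of amplitude $\eps$ and length $\rho\eps^{-2}$ has $L^2$ norm of order $\sqrt\rho$. Thus its norm should grow from $\sqrt\rho$ to $\sqrt\rho/(1-s)$, and we are free to take $\rho$ small, then $s$ close to $1$, and finally $\eps\to0$.

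\section{Mathematical setup}\label{sec:setup}

\subsection{Periodic waves}

A periodic wave is a nonconstant periodic equilibrium $\phi$ of \eqref{gkdvc}. It satisfies
\begin{equation}\label{profile}
\tfrac12(\phi')^2=R(\phi;p),\qquad R(u;p)=E+\mu u+\tfrac c2u^2-F(u),\qquad p=(E,\mu,c).
\end{equation}
We take $\phi$ to be even, with a maximum at $0$, and denote its least period by $X$. Its extreme values $u_-<u_+$ are consecutive simple zeros of $R$. In terms of the second divided difference of $F$,
\[
R(u;p)=(u-u_-)(u_+-u)\big(F[u_-,u,u_+]-c/2\big).
\]
Hence the periodic waves, up to translation, form the connected open set
\begin{equation}\label{family}
\mathcal W=\Big\{(u_-,u_+,c): u_-<u_+,\ c<2\min_{u\in[u_-,u_+]}F[u_-,u,u_+]\Big\}\subset\R^3,
\end{equation}
and $p$ is a local coordinate on $\mathcal W$. The action and its gradient with respect to $p$ are
\begin{equation}\label{action}
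\Theta(p)=2\int_{u_-}^{u_+}\sqrt{2R(u;p)}\,du,\qquad
\nabla\Theta=\Big(X,\ \int_0^X\phi,\ \tfrac12\int_0^X\phi^2\Big).
\end{equation}
We write $\Theta''$ and $\Theta'''$ for the second and third derivatives in $p$, extended multilinearly to $\C^3$, and set
\[
S=\begin{pmatrix}0&0&-1\\0&1&0\\-1&0&0\end{pmatrix}.
\]
Our two hypotheses are finite-dimensional.

\begin{hypothesis}\label{hyp:distinct}
The matrix $S\Theta''$ has three distinct nonzero eigenvalues $\sigma_j\in\C$.
\end{hypothesis}

\noindent Let $r_j$ be corresponding eigenvectors, taken real when $\sigma_j$ is real, and let $v_j=X/\sigma_j$. Since $S$ and $\Theta''$ are symmetric and invertible, $\Theta''(r_j,r_k)=0$ if and only if $j\ne k$.

\begin{hypothesis}\label{hyp:cubic}
$\Theta'''(r_1,r_2,r_3)\ne0$.
\end{hypothesis}

\begin{remark}
With the phase $\theta$ as spatial variable, Whitham's equations \cite{Whi} read $\partial_t\nabla\Theta+S\partial_\theta p=0$. The $v_j$ are their characteristic speeds relative to the wave, and $\Theta'''(r_1,r_2,r_3)$ is the Frobenius obstruction to the existence of Riemann invariants. We will not use this interpretation.
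\end{remark}

\subsection{Modulated distance}

Let $I_n=[nX,(n+1)X]$, and define
\begin{equation}\label{distance}
d(u,\phi)^2=\sum_{n\in\Z}\ \inf_{\gamma\in\R}\|u-\phi(\cdot+\gamma)\|_{L^2(I_n)}^2 .
\end{equation}
This distance is $1$-Lipschitz in $u$ with respect to $L^2(\R)$. By Poincar\'e's inequality on each cell,
\[
d(u,\phi)\le\|u-\phi(\cdot+\psi)\|_{L^2(\R)}+C\|\psi_x\|_{L^2(\R)}
\]
for every phase function $\psi$, bounded or not. If $|\psi_x|\le1/2$, a change of variables gives the same bound, up to a constant, with $u(\cdot+\psi)-\phi$ on the right. A lower bound on $d$ is therefore a lower bound on the space-modulated distance.

For $w_0\in C_c^\infty(\R)$, the energy method gives a unique solution $u\in\phi+C([0,T);H^\infty(\R))$ of \eqref{gkdvc} with $u(0)=\phi+w_0$. It persists while $\|u-\phi\|_{H^2}$ is bounded. As in \cite{Kato83}, a bound in $H^1$ is enough. Indeed, let $y=(u-\phi)_x$. The terms $\int f''(u)yy_x^2$ cancel in the time derivative of $\int(y_x^2-\frac53f'(u)y^2)$, and the other terms are bounded by $C(1+\|y_x\|_{L^2}^2)$, where $C$ depends on $\|u-\phi\|_{H^1}$.

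\begin{definition}\label{def:unstable}
The wave $\phi$ is \emph{unstable} if, for all $k\in\mathbb N$ and $\delta,K>0$, there are $w_0\in C_c^\infty(\R)$ with $\|w_0\|_{H^k}\le\delta$ and $t>0$ such that the solution with $u(0)=\phi+w_0$ exists on $[0,t]$ and satisfies $d(u(t),\phi)>K$.
\end{definition}

\subsection{Eigenvalue problem}

The linearization of \eqref{gkdvc} is $w_t=Aw$, where $A=\partial_xL$ and $L=-\partial_x^2+c-f'(\phi)$. On $X$-periodic functions, with inner product $\ip gh=\int_0^Xg\overline h$, define
\[
D_\xi=-i\partial_x+\xi,\qquad L_\xi=D_\xi^2+c-f'(\phi),\qquad A_\xi=iD_\xi L_\xi,\qquad \xi\in\R .
\]
We recall some standard facts \cite{BJ,HK}. The operators $A_\xi$ form an analytic family with compact resolvent, and the union of their spectra is the spectrum of $A$ on $L^2(\R)$. With $\ell=2\pi/X$, the operators $A_{\xi+\ell}$ and $A_\xi$ are conjugate through multiplication by $e^{i\ell x}$. The reversor $g\mapsto\overline{g(-\cdot)}$ anticommutes with $A_\xi$, so the spectrum is symmetric under $\lambda\mapsto-\overline\lambda$. Finally, $\lambda$ is an eigenvalue of $A_\xi$ if and only if
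\begin{equation}\label{evans}
\det\big(\mathcal M(\lambda)-e^{i\xi X}\big)=0,
\end{equation}
where the entire function $\mathcal M(\lambda)$ is the monodromy matrix of $Aw=\lambda w$.

We write eigenvalues as $\lambda=-i\omega$. The \emph{energy} of an eigenfunction $w$ is $\ip{L_\xi w}w$, and its sign is the \emph{Krein signature}.

\begin{lemma}\label{lem:hill}
For $\xi\notin\ell\Z$, the operator $L_\xi$ is invertible and has exactly two negative eigenvalues. On odd functions, $L_0$ is nonnegative and its kernel is spanned by $\phi'$.
\end{lemma}
\begin{proof}
We have $L\phi'=0$, and $\phi'$ has two zeros per period. By the oscillation theorem for Hill's equation \cite{MW}, $0$ is the upper end of the second spectral band or the lower end of the third. These ends are attained only for $\xi\in\ell\Z$. Since $\phi'$ does not vanish in $(0,X/2)$, it is the Dirichlet ground state on that interval.
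\end{proof}

For $0<|\xi|\le\ell/2$, let $B_\xi=\xi D_\xi^{-1}$. Then $\|B_\xi\|\le1$, and $B_\xi$ extends analytically to $\xi=0$ as the projection onto constants. With $\omega=\xi v$, the eigenvalue problem is $(L_\xi+vB_\xi)w=0$. To remove the translation mode, we write
\begin{equation}\label{coords}
w=z-\frac{\kappa}{i\xi}\phi',\qquad Z=(z,\kappa)\in\cZ=\{z\in H^1_{\rm per}:z\perp\phi'\}\times\C .
\end{equation}
Let $m=z+\kappa\phi$. Since $L_\xi\phi'=-2i\xi\phi''+\xi^2\phi'$ and $w=m-\kappa\xi^{-1}D_\xi\phi$, the forms $\ip{L_\xi w}w$ and $\ip{B_\xi w}w$ become
\begin{equation}\label{forms}
\begin{aligned}
\fl_\xi(Z)&=\ip{L_\xi z}z+4\Re\big(\kappa\ip{\phi''}z\big)+|\kappa|^2\|\phi'\|^2,\\
\fb_\xi(Z)&=\ip{B_\xi m}m-2\Re\big(\kappa\ip\phi m\big)+|\kappa|^2\|\phi\|^2 .
\end{aligned}
\end{equation}
These are bounded Hermitian forms on $\cZ$, and they are analytic in $\xi$, including at $\xi=0$. The form $\fl_\xi$ is a compact perturbation of a coercive form. We identify forms with the operators which represent them.

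\begin{definition}\label{def:splitting}
The wave $\phi$ has a \emph{Krein splitting} if, for $|\xi|\le\ell/2$ and $j=1,2$, there are continuous $v_j(\xi)\in\R$ and $Z_j(\xi)\in\ker(\fl_\xi+v_j(\xi)\fb_\xi)$ such that $v_1(\xi)v_2(\xi)<0$ and $\fl_\xi(Z_j(\xi))<0$.
\end{definition}

\section{Instability of periodic waves}\label{sec:main}

Our first result is an instability criterion for an individual wave. Its proof occupies Section~\ref{sec:proofmain}.

\begin{theorem}\label{th:criterion}
Let $f\in C^\infty(\R)$. Every periodic wave which satisfies Hypotheses~\ref{hyp:distinct} and~\ref{hyp:cubic} is unstable.
\end{theorem}

Outside the integrable cases, the criterion holds almost everywhere. This is proved in Section~\ref{sec:proofgeneric}.

\begin{theorem}\label{th:generic}
Let $f$ be real analytic on $\R$, and suppose that $f$ is not a polynomial of degree at most three. Then there is a real analytic function $\Delta:\mathcal W\to\R$, not identically zero, such that every wave with $\Delta\ne0$ is unstable. In particular, the unstable waves contain an open and dense subset of $\mathcal W$ of full measure.
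\end{theorem}

\begin{remark}\label{rem:scope}
The growing solutions in the proof are long packets of small amplitude. Their initial data are not small in $L^1$, and we do not claim that they leave an $L^\infty$ neighborhood of $\phi$.
\end{remark}

\section{Waves of large period}\label{sec:long}

We now apply the criterion to trains of well-separated solitary waves. This provides the example needed for Theorem~\ref{th:generic}, and it shows that the instability need not be visible in the linearization.

\begin{hypothesis}\label{hyp:soliton}
We have $F(0)=f(0)=f'(0)=0$ and $c>0$, and the function $\frac c2u^2-F(u)$ has a first positive zero, which is simple. The corresponding positive, even solitary wave $Q$ satisfies $M>0$, where
\[
M=\int_\R Q\,\partial_cQ\,dx,\qquad M_c=\int_\R\partial_cQ\,dx .
\]
\end{hypothesis}

\noindent The condition $M>0$ is the usual stability condition for $Q$. For small $h>0$, let $\phi_h$ be the periodic wave near $Q$ with $p=(-h,0,c)$. Its period $X$ tends to infinity as $h\to0$. The next theorem is proved in Section~\ref{sec:prooflong}.

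\begin{theorem}\label{th:long}
Assume Hypothesis~\ref{hyp:soliton}. For sufficiently small $h>0$, the following hold for $\phi=\phi_h$.
\begin{enumerate}[(i)]
\item Hypothesis~\ref{hyp:distinct} is satisfied, and the eigenvectors can be normalized so that
\begin{equation}\label{longcubic}
\Theta'''(r_1,r_2,r_3)=\frac{X}{2c^{3/2}}\big(3cM_c-f''(0)M+o(1)\big)\qquad\text{as }h\to0.
\end{equation}
In particular, $\phi$ is unstable if $3cM_c\ne f''(0)M$.
\item The spectrum of $A$ on $L^2(\R)$ is purely imaginary. Moreover, $e^{tA}w_0=z(t)+\psi(t)\phi'$ with
\[
\sup_{t\in\R}\big(\|z(t)\|_{H^1(\R)}+\|\psi_x(t)\|_{L^2(\R)}\big)\le C_h\|w_0\|_{H^1(\R)} .
\]
\end{enumerate}
\end{theorem}

For $f(u)=u^4$, scaling shows that $\int Q^2$ and $\int Q$ are positive multiples of $c^{1/6}$ and $c^{-1/6}$. Thus $M>0>M_c$, while $f''(0)=0$.

\begin{corollary}
For the quartic gKdV equation, all waves $\phi_h$ of sufficiently large period are spectrally stable, linearly stable modulo phase, and nonlinearly unstable.
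\end{corollary}

\section{Proof of Theorem~\ref{th:criterion}}\label{sec:proofmain}

We first describe the spectrum near the origin. We then assume that $\phi$ is not unstable and show that this forces an explosive triad to exist. A solution built on that triad gives a contradiction. We fix an even cutoff $\zeta\in C_c^\infty(-2,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$.

\subsection{Block reduction}

For $U\in H^1_{\rm per}$ and a constant $J>0$, let
\begin{equation}\label{defG}
\mathcal G(U,J;p)=\int_0^X\Big(\frac{(U')^2}{2J}+JR(U;p)\Big)dy,
\end{equation}
where $X$ is the period of our fixed wave. For nearby $p$, let $J(p)=X(p)/X$ and $U(p)=\phi_p(J(p)\,\cdot)$. By \eqref{profile}, this is a critical point of $\mathcal G(\cdot,\cdot;p)$, with critical value $\Theta(p)$. Let $Z[r]$ be the derivative of $(U(p),J(p))$ in the direction $r\in\C^3$. Its first component is even, so $Z[r]\in\cZ$.

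The Hessian of $\mathcal G$ at $(\phi,1)$ is $\fl_0$, and the derivative of $\nabla_p\mathcal G$ with respect to $(U,J)$ is
\[
NZ=\Big(X\kappa,\ \int_0^X(z+\kappa\phi),\ \int_0^X(\phi z+\tfrac12\kappa\phi^2)\Big).
\]
Differentiating the critical point equation and \eqref{action}, and setting $\xi=0$ in \eqref{forms}, we obtain
\begin{equation}\label{identities}
\fl_0(Z[r],Z)=-r\cdot\overline{NZ},\qquad NZ[r]=\Theta''r,\qquad \fb_0(Z)=X^{-1}(SNZ)\cdot\overline{NZ}.
\end{equation}
Let $\cZ_0=\ker N=\{(z,0):z\perp1,\phi,\phi'\}$. Part (ii) of the next lemma is a form of the known relation between the spectrum and Whitham's equations \cite{BJ,JZ}.

\begin{lemma}\label{lem:block}
Assume Hypothesis~\ref{hyp:distinct}.
\begin{enumerate}[(i)]
\item We have $\cZ=Z[\C^3]\oplus\cZ_0$, and in this decomposition
\begin{equation}\label{block}
\fl_\xi+v\fb_\xi=\begin{pmatrix}-\Theta''\big(I-\frac vXS\Theta''\big)&0\\0&\fl_0|_{\cZ_0}\end{pmatrix}+\cO(|\xi|+|\xi v|).
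\end{equation}
The forms $\fl_0|_{\cZ_0}$ and $\fl_0$ are invertible, and $\fl_0$ has negative index two.
\item For small $\xi$, the eigenvalues of $A_\xi$ in a fixed neighborhood of $0$ are $-i\omega_j(\xi)$, $j=1,2,3$. Here $\omega_j(\xi)=\xi v_j(\xi)$, where $v_j(\xi)$ is analytic and $v_j(0)=v_j$. For $\xi\ne0$, each eigenspace is spanned by the function \eqref{coords} associated with an analytic $Z_j(\xi)$ such that $Z_j(0)=Z[r_j]$.
\item None of the functions $v_j(\xi)$ is constant.
\end{enumerate}
\end{lemma}
\begin{proof}
The decomposition and \eqref{block} follow from \eqref{identities}. A null vector $(z,0)$ of the lower block is a null vector of $\fl_0$. Hence $L_0z\in\C\phi'$, so that $L_0z=0$, and $\ip{\phi''}z=0$. The constant Wronskian $z'\phi'-z\phi''$ then has integral zero, so $z\in\C\phi'$ and $z=0$. Invertibility follows from the Fredholm property, and the index from Lemma~\ref{lem:hill} by letting $\xi\to0$.

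For $v\in\C$ outside small discs around the $v_j$, the block matrix in \eqref{block} has a uniformly bounded inverse. There are therefore no eigenvalues with such $v$ when $\xi$ and $\omega=\xi v$ are small. Inside the discs we eliminate the lower block. This leaves a $3\times3$ matrix, analytic in $(v,\xi)$, whose determinant at $\xi=0$ has simple zeros at the $v_j$. The implicit function theorem gives (ii).

If $v_j(\xi)\equiv v_j$, then by \eqref{evans} and analytic continuation, $e^{-\lambda X/v_j}$ is an eigenvalue of $\mathcal M(\lambda)$ for every $\lambda\in\C$. But Gronwall's inequality for $(w,|\lambda|^{-1/3}w',|\lambda|^{-2/3}w'')$ bounds the spectral radius of $\mathcal M(\lambda)$ by $\exp(C|\lambda|^{1/3})$ for $|\lambda|\ge1$. This proves (iii).
\end{proof}

\subsection{Spectrum of a wave which is not unstable}

From here to the end of Section~\ref{sec:approx}, we assume Hypotheses~\ref{hyp:distinct} and~\ref{hyp:cubic}, and we assume that $\phi$ is not unstable. Thus there are $k$, $\delta$, and $K$ such that
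\begin{equation}\label{stable}
w_0\in C_c^\infty,\ \|w_0\|_{H^k}\le\delta\quad\Longrightarrow\quad d(u(t),\phi)\le K\ \text{ for all }t\ge0\text{ in the lifespan of }u.
\end{equation}
Let $\Pi$ be the orthogonal projection in $L^2(0,X)$ onto $\{\phi'\}^\perp$. For smooth periodic $g$,
\begin{equation}\label{Piinj}
\Pi(e^{i\xi x}g)=0\quad\Longrightarrow\quad A_\xi g=0 .
\end{equation}
We begin by bounding $d$ from below on wave packets.

\begin{lemma}\label{lem:packet}
Let $W=\sum_l e^{i(\eta_lx+\tau_l)}g_l(x)$ be a real finite sum. Suppose that the smooth $X$-periodic functions $g_l$ and the real numbers $\eta_l$ are fixed, with $\eta_l-\eta_1\notin\ell\Z$ for $l\ne1$, while $\tau_l\in\R$ may depend on $\eps$. Suppose that on each cell $I_n\subset[-\rho\eps^{-2},\rho\eps^{-2}]$,
\[
u_\eps=\phi+\eps W+\eps\gamma_n\phi'+\cO(\eps^2),
\]
with constants $\gamma_n=\cO(1)$, uniformly in $n$. Then
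$\liminf_{\eps\to0}d(u_\eps,\phi)\ge(2\rho/X)^{1/2}\|\Pi(e^{i\eta_1x}g_1)\|$.
\end{lemma}
\begin{proof}
On each of these cells, the optimal shift in \eqref{distance} is $\cO(\eps)$ modulo $X$. The distance on the cell is therefore $\eps\|\Pi W(\cdot+nX)\|+\cO(\eps^2)$. There are $2\rho\eps^{-2}/X+\cO(1)$ cells, and the average over them of $e^{-i(\eta_1nX+\tau_1)}\Pi W(\cdot+nX)$ tends to $\Pi(e^{i\eta_1x}g_1)$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:local}
The spectrum of $A_\xi$ is imaginary for all $\xi\in\R$. Let $-i\omega_0\ne0$ be an eigenvalue of $A_{\xi_0}$, and let $P(\xi)$ be the Riesz projection for the eigenvalues of $A_\xi$ near it. For $\xi$ near $\xi_0$,
\[
P(\xi)=\sum_nP^{(n)}(\xi),\qquad A_\xi P^{(n)}(\xi)=-i\omega^{(n)}(\xi)P^{(n)}(\xi),
\]
with distinct real analytic functions $\omega^{(n)}$ and analytic projections $P^{(n)}$. If $P^{(n)}$ has rank one, then the energy of a vector spanning its range is nonzero.
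\end{lemma}
\begin{proof}
At first we allow $\omega_0\in\C\setminus\{0\}$. Take $\xi\notin\frac\ell2\Z$ near $\xi_0$, and $g\in\operatorname{ran}P(\xi)$ with $\|g\|=1$. Let
\[
W(t,x)=2\Re\big(e^{i\xi x}e^{tA_\xi}g\big),\qquad u^a=\phi+\eps\zeta(\eps^2x/\rho)W .
\]
Since $g$ is bounded in $C^k$, we can fix $\rho$, independently of $\xi$ and $g$, so that $\|u^a(0)-\phi\|_{H^k}\le\delta$ for small $\eps$. On a bounded time interval, the residual of $u^a$ in \eqref{gkdvc} and its derivatives are $\cO(\eps^2)$, with support of length $\cO(\eps^{-2})$. The residual is thus $\cO(\eps)$ in $H^2$. By the $H^2$ energy estimate, the solution with $u(0)=u^a(0)$ exists on that interval, and $\|u-u^a\|_{H^2}=\cO(\eps)$. Letting $\eps\to0$ in \eqref{stable} and using Lemma~\ref{lem:packet}, we get
\[
\|\Pi(e^{i\xi x}e^{tA_\xi}g)\|\le K(X/2\rho)^{1/2},\qquad t\ge0 .
\]
By \eqref{Piinj}, $g\mapsto\|\Pi(e^{i\xi x}g)\|$ is a norm on $\operatorname{ran}P(\xi)$ at $\xi=\xi_0$. By continuity it is uniformly equivalent to $\|g\|$ for nearby $\xi$. Hence $\|e^{tA_\xi}P(\xi)\|\le C$ for $t\ge0$, and the bound extends by continuity to all real $\xi$ near $\xi_0$.

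Together with reversibility, this shows that all nonzero eigenvalues are imaginary and semisimple. The eigenprojection for $-i\omega$ is the time average of $e^{i\omega t}e^{tA_\xi}P(\xi)$, so its norm is at most $C$. We now use analytic perturbation theory for matrices \cite[Section~II.1]{Kato}. The frequencies are given by Puiseux series in $\xi-\xi_0$. All of their branches are real on both sides of $\xi_0$, so they are power series. The eigenprojections are then meromorphic, and the bound excludes a pole.

Finally, $L_\xi A_\xi=-A_\xi^*L_\xi$ gives $L_\xi P^{(n)}=(P^{(n)})^*L_\xi$, first for $\xi\ne\xi_0$ and then by continuity. If $w$ spans the range of $P^{(n)}$ and has zero energy, then $\ip{L_\xi w}g=\ip{L_\xi w}{P^{(n)}g}=0$ for all $g$. Thus $A_\xi w=0$, which is false.
\end{proof}

In particular, the $\omega_j(\xi)$ in Lemma~\ref{lem:block} are real, and they give simple eigenvalues for small $\xi\ne0$. Each has the same signature on both sides of $\xi=0$, namely the sign of $\fl_0(Z[r_j])=-\Theta''(r_j,r_j)\ne0$. The next lemma uses the standard variational argument for separable Hamiltonian systems (see \cite{LZ}).

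\begin{lemma}\label{lem:coperiodic}
The form $\fl_0$ is positive on $\cZ_0$. Consequently, exactly two of the three branches $\omega_j$ have negative signature, and no eigenfunction of $A_0$ with nonzero eigenvalue has negative energy.
\end{lemma}
\begin{proof}
Odd functions are covered by Lemma~\ref{lem:hill}. Let $Y$ be the space of real, even functions in $H^1_{\rm per}$ which are orthogonal to $1$ and $\phi$. For $w\in Y$, the odd primitive $\partial^{-1}w$ is periodic and orthogonal to $\phi'$. Let $y\perp\phi'$ be the odd solution of $L_0y=\partial^{-1}w$. The form $T(w)=\ip y{\partial^{-1}w}$ is equivalent to $\|w\|_{H^{-2}}^2$, so
$\ip{L_0w}w\ge\frac12\|w\|_{H^1}^2-CT(w)$.
Hence $\ip{L_0w}w/T(w)$ attains its minimum on $Y\setminus\{0\}$.

Suppose that the minimum is $-\lambda^2<0$. We test the Euler--Lagrange equation with $g'$, where $g\perp\phi'$ is odd, and obtain $A_0w-\lambda^2y\in\R\phi'$. Since $A_0y=w$, it follows that $A_0^2w=\lambda^2w$, which contradicts Lemma~\ref{lem:local}. Thus $\fl_0\ge0$ on $\cZ_0$. Lemma~\ref{lem:block}(i) now gives positivity and the count of signatures. For the last claim, note that the range of $A_0$ is orthogonal to $1$ and $\phi$.
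\end{proof}

We number the branches so that $\omega_1$ and $\omega_2$ have negative signature.

\begin{lemma}\label{lem:global}
Each $\omega_j$ extends to a real analytic function on $\R$. Outside a discrete set of $\xi$, the number $-i\omega_j(\xi)$ is a simple nonzero eigenvalue of $A_\xi$, with negative signature for $j=1,2$ and positive signature for $j=3$. The function $\omega_3$ vanishes only at $0$, and
\begin{equation}\label{checker}
\operatorname{sign}\big(\omega_1(\xi_1)\omega_2(\xi_2)\big)=-\operatorname{sign}\big(\sin(\pi\xi_1/\ell)\sin(\pi\xi_2/\ell)\big).
\end{equation}
In particular, $\phi$ has a Krein splitting.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:hill}, $0$ is an eigenvalue of $A_\xi$ only for $\xi\in\ell\Z$. By Lemmas~\ref{lem:block} and~\ref{lem:local}, the closed set $\{(\xi,\omega):-i\omega\in\operatorname{spec}A_\xi\}$ is therefore locally a finite union of analytic graphs. So a branch can be continued as long as it stays bounded.

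Fix $\xi_*$, and let $\eta\in\xi_*+\ell/2+\ell\Z$. For $|\xi-\xi_*|\le\ell/4$ we have $\|(D_\xi^3-\eta^3)^{-1}D_\xi\|\le C/|\eta|$, so $D_\xi L_\xi-\eta^3$ is invertible when $|\eta|$ is large. A branch cannot cross the levels $\omega=-\eta^3$, and hence it stays bounded as $\xi\to\xi_*$. Along a branch, the rank of the projection $P^{(n)}$ and the signature are constant where $\omega\ne0$, by Lemma~\ref{lem:local}. Near a zero, the branch is a translate of one of the three branches at the origin, so they are preserved there too.

It follows that every zero of $\omega_3$ has slope $v_3$, and that every zero of $\omega_1$ or $\omega_2$ has slope $v_1$ or $v_2$. Consecutive simple zeros have slopes of opposite sign, so $\omega_3$ has only one zero. By Lemma~\ref{lem:coperiodic}, $\omega_1$ and $\omega_2$ vanish at every point of $\ell\Z$. Hence $v_1v_2<0$, and \eqref{checker} follows. The speeds $\omega_j(\xi)/\xi$, $j=1,2$, and their eigenvectors give a Krein splitting.
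\end{proof}

\subsection{Coupling coefficient}

A \emph{triad} is a zero $(\xi_1,\xi_2)\in\R^2$ of the analytic function
\[
\Omega(\xi_1,\xi_2)=\omega_1(\xi_1)+\omega_2(\xi_2)+\omega_3(\xi_3),\qquad \xi_3=-\xi_1-\xi_2 .
\]
For a triad, we write $\omega_j=\omega_j(\xi_j)$ and $\theta_j=\xi_jx-\omega_jt$, so that $\theta_1+\theta_2+\theta_3=0$. Given eigenfunctions $w_j$ on the three branches, the coupling coefficient is
\[
\Gamma=\int_0^Xf''(\phi)w_1w_2w_3\,dx .
\]
Since $\nabla\Omega(0)=(v_1-v_3,v_2-v_3)\ne0$, the triads near the origin form an analytic arc
\begin{equation}\label{arc}
(\xi_1,\xi_2,\xi_3)=\tau\xi^0+\cO(\tau^2),\qquad \xi^0=(v_2-v_3,\ v_3-v_1,\ v_1-v_2).
\end{equation}
On this arc the eigenfunctions \eqref{coords} can be as large as $1/\tau$, but the singular terms in $\Gamma$ cancel. We prove this with Whitham's averaged Lagrangian.

\begin{lemma}\label{lem:coupling}
On the arc \eqref{arc}, let $w_j$ be given by \eqref{coords} with $(z_j,\kappa_j)=Z_j(\xi_j)$. Then $\Gamma\to-\Theta'''(r_1,r_2,r_3)$ as $\tau\to0$.
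\end{lemma}
\begin{proof}
Let $\mathfrak M$ denote the mean value over $(t,x)\in\R^2$. With $u=q_x$, equation \eqref{gkdvc} is the Euler--Lagrange equation of
\[
\mathcal S(q)=\mathfrak M\big[-\tfrac12q_tq_x+\tfrac12q_{xx}^2+\tfrac c2q_x^2-F(q_x)\big].
\]
Let $q^0(x)$ be a primitive of $\phi$. For $j=1,2,3$, let $q_j$ and $\psi_j$ be real, smooth, quasi-periodic functions of $(t,x)$ such that $W_j=\partial_xq_j$ solves $W_t=AW$. For small $a\in\R^3$, define $q^a$ by
\[
q^a(t,x)=\tilde q(t,y),\qquad x=y+\sum_ja_j\psi_j(t,y),\qquad \tilde q=q^0+\sum_ja_j(q_j+\phi\psi_j).
\]
Then $q^a-q^0$ is quasi-periodic and smooth in $a$, and $\partial_{a_j}q^a=q_j$ at $a=0$. At $q^0$, both $\mathcal S'$ and $\mathcal S''(q_j,\cdot)$ vanish on quasi-periodic variations. Therefore
\[
\partial_{a_1}\partial_{a_2}\partial_{a_3}\mathcal S(q^a)\big|_{a=0}=-\mathfrak M[f''(\phi)W_1W_2W_3].
\]
Next we compute $\mathcal S(q^a)$ in the variables $(t,y)$, which is allowed since $x-y$ is bounded. With $m=\tilde q_y$ and $J=x_y$, we have $q_x=m/J$ and $q_t=\tilde q_t-x_tm/J$. The density becomes $-\frac12\tilde q_t\tilde q_y+\mathcal H(m,J,c+x_t)$, where
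\[
\mathcal H(m,J,c)=\frac{((m/J)_y)^2}{2J}+\frac{cm^2}{2J}-JF(m/J).
\]
The first term is quadratic in $a$, and the arguments of $\mathcal H$ are affine in $a$. Thus
\begin{equation}\label{gauge}
-\mathfrak M[f''(\phi)W_1W_2W_3]=\mathfrak M[\mathcal H'''(Y_1,Y_2,Y_3)],\qquad Y_j=\big(W_j+(\phi\psi_j)_y,\ \partial_y\psi_j,\ \partial_t\psi_j\big),
\end{equation}
with $\mathcal H'''$ evaluated at $(\phi,1,c)$. By trilinearity, \eqref{gauge} also holds for complex $q_j$ and $\psi_j$.

We choose $q_j=e^{i\theta_j}(iD_{\xi_j})^{-1}w_j$ and $\psi_j=e^{i\theta_j}\kappa_j/(i\xi_j)$. The left side of \eqref{gauge} is then $-\Gamma/X$, and
\[
Y_j=e^{i\theta_j}\big(z_j+\kappa_j\phi,\ \kappa_j,\ -v_j(\xi_j)\kappa_j\big).
\]
The exponentials cancel on the right side of \eqref{gauge}, so this side is continuous at $\tau=0$. At $\tau=0$, the first component of $NZ[r_j]=\sigma_jSr_j$ shows that $-v_j\kappa_j$ is the $c$-component of $r_j$. Hence $Y_j$ is then the derivative, in the direction $r_j$, of $(J(p)U(p),J(p),c)$.

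In the variables $(m,J)=(JU,J)$, the functional \eqref{defG} is $\int_0^X(\mathcal H+\mu m+EJ)\,dy$. Replacing its critical point by the first order Taylor polynomial in $p$ changes the critical value $\Theta(p)$ only at fourth order. The terms $\mu m+EJ$ then become quadratic in $p$. Therefore $\Theta'''(r_1,r_2,r_3)=\int_0^X\mathcal H'''(Y_1,Y_2,Y_3)\,dy$ at $\tau=0$, which proves the lemma.
\end{proof}

\subsection{Explosive triads}

Let $\be_1=(1,0)$, $\be_2=(0,1)$, and $\be_3=(-1,-1)$. Let $\mathbb H_q\subset\Z^2$ consist of the sums of at most $q$ of the vectors $\pm\be_j$. We write $n\cdot\xi=n_1\xi_1+n_2\xi_2$, and similarly for $\omega$ and $\theta$. The components of $\xi^0$ are nonzero and sum to zero, so one of them, with index $j_*$, is strictly largest in absolute value. We call a triad \emph{admissible} if
\begin{enumerate}[(a)]
\item each $-i\omega_j$ is a simple nonzero eigenvalue of $A_{\xi_j}$;
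\item $\Gamma\ne0$;
\item $-in\cdot\omega\notin\operatorname{spec}A_{n\cdot\xi}$ for $n\in\mathbb H_6\setminus\mathbb H_1$;
\item $\xi_{j_*}$ is not congruent modulo $\ell$ to any of the other five numbers $\pm\xi_j$.
\end{enumerate}

\begin{lemma}\label{lem:triad}
There is an admissible triad with $\omega_1\omega_2>0$.
\end{lemma}
\begin{proof}
First we show that the points of \eqref{arc} with small $\tau\ne0$ are admissible. Conditions (a) and (d) are clear, and (b) follows from Lemma~\ref{lem:coupling} and Hypothesis~\ref{hyp:cubic}. By Lemma~\ref{lem:block}(ii), condition (c) says that $n\cdot\omega\ne\omega_l(n\cdot\xi)$ for $l=1,2,3$. We have
\[
n\cdot\omega-\omega_l(n\cdot\xi)=\tau\sum_{j=1,2}n_j\xi_j^0(v_j-v_l)+\cO(\tau^2).
\]
The sum is a nonzero linear function of $n$ which vanishes at $\be_l$. It remains to consider $n=\nu\be_l$, with $\nu$ an integer and $|\nu|\ge2$. The left side then equals $\nu\xi_l\big(v_l(\xi_l)-v_l(\nu\xi_l)\big)$, which is nonzero for small $\xi_l\ne0$ by Lemma~\ref{lem:block}(iii).

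Next, let $\mathcal C$ be the closure of the set of admissible triads. We use the real form of Puiseux's theorem (see \cite[Chapter~2]{Wall} and \cite[Section~3]{Mil}). Near any of its points $P$, the zero set of a nonzero real analytic function on $\R^2$ consists of $P$ and finitely many arcs which meet only at $P$. Each arc is the injective analytic image of an open interval and has $P$ as an interior point.

Along such an arc, each of (a)--(d) fails either everywhere or only at isolated points. For (a) this follows from Lemma~\ref{lem:global}, for (c) from \eqref{evans}, and for (d) it is clear. For (b), we choose the $w_j$ analytically, using Lemma~\ref{lem:local} where $\omega_j\ne0$ and using $i\xi z-\kappa\phi'$, shifted by a multiple of $\ell$, near a zero of $\omega_j$. Thus, near each of its points $P$, the set $\mathcal C$ consists of $P$ and some of these full arcs. It is a locally finite graph in which every vertex has even degree.

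Suppose that the lemma is false, and let $\mathcal Q=[0,\ell]^2$. By \eqref{checker}, $\mathcal C$ does not meet the four open squares of side $\ell$ which share an edge with $\mathcal Q$. At the three corners of $\mathcal Q$ other than the origin, $\Omega$ equals $\omega_3(-\ell)$ or $\omega_3(-2\ell)$, so these corners are not in $\mathcal C$. Hence $\mathcal C$ coincides with $\mathcal C\cap\mathcal Q$ near every point of $\mathcal Q$ except the origin. Near the origin, $\mathcal C$ is the arc \eqref{arc}. Its two halves lie in opposite open quadrants and avoid the adjacent squares, so exactly one half lies in $\mathcal Q$. Therefore $\mathcal C\cap\mathcal Q$ is a finite graph with exactly one vertex of odd degree, which is impossible.
\end{proof}

\subsection{Approximate solution}\label{sec:approx}

Fix the triad from Lemma~\ref{lem:triad}. Its energies $\mathsf e_j=\ip{L_{\xi_j}w_j}{w_j}$ have signs $(-,-,+)$, and $\omega_3=-\omega_1-\omega_2$. Thus we can scale the $w_j$ so that $\omega_j/\mathsf e_j=\varsigma$ for all $j$, with one $\varsigma\in\{\pm1\}$. Choose $a_*\ne0$ with $a_*=i\varsigma\overline\Gamma\,\overline{a_*}^{\,2}$. For $\rho>0$ and $0\le s\le s_*<1$, the functions
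\begin{equation}\label{amplitude}
a_j(s,\chi)=\frac{a_*\zeta(\chi/\rho)}{1-s\zeta(\chi/\rho)},\qquad j=1,2,3,
\end{equation}
solve \eqref{threewave}. With $s=\eps t$ and $\chi=\eps^2x$, we look for an approximate solution
\begin{equation}\label{ansatz}
u^a=\phi(y)+\sum_{q=1}^6\eps^qU_q(s,\chi,\theta_1,\theta_2,y),\qquad y=x+\sum_{q=2}^6\eps^{q-1}\gamma_q(s,\chi),
\end{equation}
where $U_1=2\Re\sum_ja_je^{i\theta_j}w_j(y)$. Its residual is $\mathcal R=u^a_t+(u^a_{xx}-cu^a+f(u^a))_x$.

\begin{lemma}\label{lem:approx}
There are smooth $U_q$ and $\gamma_q$, independent of $\eps$ and supported in $|\chi|\le2\rho$, such that $\gamma_q(0,\chi)=0$ and $\|\mathcal R(t)\|_{H^2}\le C\eps^6$ for $0\le t\le s_*/\eps$.
\end{lemma}
\begin{proof}
Let $\mathcal T_q$ be the space of real functions $U=\sum_{n\in\mathbb H_q}\hat U_n(y)e^{in\cdot\theta}$ with smooth $X$-periodic coefficients. Let $\nabla=\partial_y+\xi\cdot\partial_\theta$, and for $\beta\in\R$ define
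\begin{align*}
\mathcal D(U,\beta)&=-\omega\cdot\partial_\theta U+\nabla\big(\nabla^2-c+f'(\phi)\big)U+\beta\phi',\\
\mathcal PU&=\Big(\big(\ip{\hat U_{\be_j}}{L_{\xi_j}w_j}\big)_{j=1}^3,\ \ip{\hat U_0}1,\ \ip{\hat U_0}\phi\Big)\in\C^3\times\R^2 .
\end{align*}
We claim that if $q\le6$, $G\in\mathcal T_q$, and $\mathcal PG=0$, then for every $b\in\C^3\times\R^2$ the problem
\begin{equation}\label{cell}
\mathcal D(U,\beta)=G,\qquad \mathcal PU=b,\qquad \hat U_0\perp\phi'
\end{equation}
has a unique solution in $\mathcal T_q\times\R$. On the $n$th harmonic, $\mathcal D(\cdot,0)$ acts as $-in\cdot\omega-A_{n\cdot\xi}$. This is invertible for $n\notin\mathbb H_1$, by (c). For $n=\be_j$, its kernel is $\C w_j$ and its range is $\{L_{\xi_j}w_j\}^\perp$, by (a), and $\mathsf e_j\ne0$. For $n=0$, let $g$ be a periodic primitive of $\hat G_0$. Then $g\perp\phi'$, and we must solve $L_0\hat U_0+g=\beta\phi+\text{const}$. The component of $\hat U_0$ in $\operatorname{span}\{1,\phi\}$ is fixed by $b$. The remaining component is determined because $\fl_0|_{\cZ_0}$ is invertible, and $\beta$ is then determined as well. This proves the claim.

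Now substitute \eqref{ansatz} into \eqref{gkdvc}, and write $\beta_q=\partial_s\gamma_q$. The terms of order $1$ and $\eps$ vanish. At order $\eps^2$ we get
\[
\mathcal D(U_2,\beta_2)+\partial_sU_1+\tfrac12\nabla\big(f''(\phi)U_1^2\big)=0 .
\]
Since $D_{\xi_j}L_{\xi_j}w_j=-\omega_jw_j$, the first three solvability conditions are \eqref{threewave}. The fourth is automatic. The fifth is $\sum_j|a_j|^2\int_0^X\phi'f''(\phi)|w_j|^2=0$, which holds since $|w_j|^2$ is even by reversibility and simplicity.

At order $\eps^q$, for $3\le q\le6$, we get
\[
\mathcal D(U_q,\beta_q)+\partial_sU_{q-1}+\beta_{q-1}\partial_yU_1+\nabla\big(f''(\phi)U_1U_{q-1}\big)+2(\partial_\chi\gamma_{q-1})\phi'''=G_q,
\]
where $G_q\in\mathcal T_q$ depends only on $U_l$ and $\gamma_l$ with $l\le q-2$ and on their derivatives. Suppose that these are known and that the solvability conditions at order $\eps^{q-1}$ hold. By \eqref{cell}, $(U_{q-1},\beta_{q-1})$ is then a known real-affine function of $b=\mathcal PU_{q-1}$. Since $\mathcal P\phi'''=0$, the solvability conditions at order $\eps^q$ form an inhomogeneous linear ODE in $s$ for $b$, with coefficients which are smooth in $(s,\chi)$. We solve it on $[0,s_*]$ with $b(0,\chi)=0$ and set $\gamma_{q-1}=\int_0^s\beta_{q-1}$. At the last order we take $\mathcal PU_6=0$ and $\gamma_6=\int_0^s\beta_6$.

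All of these functions vanish for $|\chi|\ge2\rho$. The residual and its derivatives are thus $\cO(\eps^7)$ on an interval of length $4\rho\eps^{-2}$, and they vanish elsewhere.
\end{proof}

\subsection{Energy estimate}

The group $e^{tA}$ is unbounded on $L^2(\R)$ because of the drift in phase, and $L$ is indefinite. We deal with the first problem by modulation and with the second by reversing the sign of the energy on the two negative branches. In this subsection we assume only Hypothesis~\ref{hyp:distinct} and the existence of a Krein splitting.

Write $w=\int_{-\ell/2}^{\ell/2}e^{i\xi x}\check w(\xi,x)\,d\xi$ for the Bloch decomposition of a real function $w$, and define
\[
\psi=\Lambda w=\int_{-\ell/2}^{\ell/2}e^{i\xi x}\frac{\ip{\check w(\xi)}{\phi'}}{\|\phi'\|^2}\,d\xi,\qquad z=w-\psi\phi',\qquad [w]^2=\|z\|_{H^1}^2+\|\psi_x\|_{L^2}^2 .
\]
The function $\psi$ is real, and its Fourier transform has compact support. Hence $\Lambda$ is bounded between any two Sobolev spaces $H^q(\R)$, and all derivatives of $\psi_x$ are controlled by $\|\psi_x\|_{L^2}$.

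\begin{lemma}\label{lem:form}
There is a bounded self-adjoint operator $\mathcal K$ on $L^2(\R)$ such that the form $\mathcal E(w)=((L+\mathcal K)w,w)_{L^2(\R)}$ is conserved by $e^{tA}$ and is equivalent to $[w]^2$. In addition,
\begin{equation}\label{gradient}
\|(L+\mathcal K)w+z_{xx}\|_{L^2}+\|\Lambda Aw\|_{H^1}\le C[w].
\end{equation}
\end{lemma}
\begin{proof}
Normalize the splitting so that $\fl_\xi(Z_j)=-1$. Since $v_1(\xi)\ne v_2(\xi)$, the vectors $Z_1$ and $Z_2$ are $\fl_\xi$-orthogonal. By Lemmas~\ref{lem:hill} and~\ref{lem:block}, $\fl_\xi$ is invertible with negative index two for all $|\xi|\le\ell/2$. Therefore
\begin{equation}\label{flipped}
\fl_\xi(Z)+2|\fl_\xi(Z,Z_1)|^2+2|\fl_\xi(Z,Z_2)|^2
\end{equation}
is positive definite. It is a compact perturbation of a coercive form and is continuous in $\xi$, so it is uniformly coercive on $\cZ$.

Let $w_j(\xi)$ be the eigenfunction \eqref{coords} associated with $Z_j(\xi)$, and let $\mathcal K$ act on the fibers by
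\[
g\mapsto2\sum_{j=1,2}\ip g{L_\xi w_j}L_\xi w_j .
\]
The functions $L_\xi w_j=-v_j\big(B_\xi(z_j+\kappa_j\phi)-\kappa_j\phi\big)$ are uniformly bounded in $L^2$, so $\mathcal K$ is bounded. The coordinates \eqref{coords} of $\check w$ are $Z=(\check z,-i\xi\hat\psi)$, and $\ip{\check w}{L_\xi w_j}=\fl_\xi(Z,Z_j)$. By Parseval's identity, $\|\mathcal Kw\|_{L^2}\le C[w]$, and $\mathcal E$ is a constant multiple of the integral of \eqref{flipped}.

The linear flow conserves $\ip{L_\xi g}g$, and it multiplies $\ip g{L_\xi w_j}$ by $e^{-i\xi v_jt}$. Thus it conserves \eqref{flipped} for $\xi\ne0$, and hence $\mathcal E$. Finally, \eqref{gradient} follows from $L(\psi\phi')=-2\psi_x\phi''-\psi_{xx}\phi'$.
\end{proof}

\begin{lemma}\label{lem:error}
Let $u^a=\phi+w^a$ be smooth for $0\le t\le s_*/\eps$. Suppose that $w^a$ has compact support, that $w^a$ and each of its derivatives are uniformly $\cO(\eps)$, and that the residual satisfies $\|\mathcal R\|_{H^2}\le C\eps^6$. Then for small $\eps$, the solution with $u(0)=u^a(0)$ exists on $[0,s_*/\eps]$ and satisfies $\|u-u^a\|_{H^1}\le C\eps^4$.
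\end{lemma}
\begin{proof}
The error $w=u-u^a$ solves
\[
w_t=Aw-(Vw+\mathcal N)_x-\mathcal R,
\]
where $V=f'(u^a)-f'(\phi)=\cO(\eps)$ and $\mathcal N=f(u^a+w)-f(u^a)-f'(u^a)w$. Let $\tilde w=(I+w^a_x\Lambda)^{-1}w$, and decompose $\tilde w=z+\psi\phi'$ as above. Then
\[
w=z+\psi u^a_x .
\]
Set $Y^2=[\tilde w]^2+\eps^2\|\psi\|_{L^2}^2$. We work on the maximal time interval on which $Y\le\eps^4$. There,
\begin{equation}\label{bootstrap}
\|w\|_{H^1}+\|\psi\|_{H^2}\le CY/\eps,\qquad \|\mathcal N\|_{H^1}\le CY^2/\eps^2\le C\eps^2Y .
\end{equation}

First we estimate $G=\tilde w_t-A\tilde w$. Differentiating the definition of $\mathcal R$ gives $w^a_{xt}=Aw^a_x-(Vu^a_x)_x+\mathcal R_x$. When we substitute $w=\tilde w+\psi w^a_x$ into the equation for $w$, the terms $\psi(Vu^a_x)_x$ therefore cancel. What remains is
\[
G=-(Vz+\mathcal N)_x+G_1,\qquad G_1=-\psi_tw^a_x+[A,\psi]w^a_x-\psi_xVu^a_x-\psi\mathcal R_x-\mathcal R .
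\]
The commutator $[A,\psi]$ involves only derivatives of $\psi$. Using $\psi_t=\Lambda A\tilde w+\Lambda G$, \eqref{gradient}, and \eqref{bootstrap}, we get
\[
\|G_1\|_{H^1}\le C(\eps\|\psi_t\|_{H^1}+\eps Y+\eps^6),\qquad \|\psi_t\|_{H^1}\le C(Y+\|G_1\|_{L^2}).
\]
For small $\eps$, it follows that
\begin{equation}\label{Gbounds}
\|\psi_t\|_{H^1}\le C(Y+\eps^6),\qquad \|G\|_{L^2}+\|G_1\|_{H^1}\le C(\eps Y+\eps^6).
\end{equation}

In the rest of the proof, $\approx$ denotes equality up to $\cO(\eps Y^2+\eps^6Y)$. By Lemma~\ref{lem:form} and \eqref{Gbounds},
\[
\tfrac12\tfrac d{dt}\mathcal E(\tilde w)=\Re\big((L+\mathcal K)\tilde w,G\big)\approx-\int z_{xx}G\approx\int z_{xx}(Vz)_x+\int z_{xx}\mathcal N_x .
\]
The first integral on the right equals $-\int(V_{xx}zz_x+\frac32V_xz_x^2)\approx0$. In the second we may replace $z$ by $w$, by \eqref{bootstrap}. To cancel the resulting term, let
\[
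\mathcal E_3=\int\Big(F(u^a+w)-F(u^a)-f(u^a)w-\tfrac12f'(u^a)w^2\Big)dx .
\]
Then $|\mathcal E_3|\le C\|w\|_{H^1}^3\le C\eps Y^2$. Since $\|w_t+w_{xxx}\|_{L^2}\le C(Y/\eps+\eps^6)$, we have
\[
\tfrac d{dt}\mathcal E_3\approx\int\mathcal Nw_t\approx\int w_{xx}\mathcal N_x .
\]
Also, $\frac d{dt}\eps^2\|\psi\|_{L^2}^2\approx0$ by \eqref{Gbounds}. Thus $\mathcal F=\frac12\mathcal E(\tilde w)-\mathcal E_3+\eps^2\|\psi\|_{L^2}^2$ is equivalent to $Y^2$ and satisfies
\[
\mathcal F'\le C\eps\mathcal F+C\eps^{11},\qquad \mathcal F(0)=0 .
\]
Hence $Y\le C\eps^5$ for $t\le s_*/\eps$, which improves the bound $Y\le\eps^4$ when $\eps$ is small. Since an $H^1$ bound allows the solution to be continued, the lemma follows.
\end{proof}

\subsection{Completion of the proof}

Assume \eqref{stable}. By Lemma~\ref{lem:global}, $\phi$ has a Krein splitting, so Lemma~\ref{lem:error} applies to the function $u^a$ from Lemma~\ref{lem:approx}. By \eqref{amplitude} and \eqref{ansatz},
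\[
\limsup_{\eps\to0}\|u^a(0)-\phi\|_{H^k}\le C_k\sqrt\rho,
\]
where $C_k$ does not depend on $\rho$ or $s_*$. Fix $\rho$ with $C_k\sqrt\rho<\delta$.

At $t=s_*/\eps$ and for $|x|\le\rho\eps^{-2}$, we have $a_j=a_*/(1-s_*)$ and $u^a=\phi+\eps U_1+\eps\gamma_2\phi'+\cO(\eps^2)$, with $y$ replaced by $x$. The function $\gamma_2$ varies by $\cO(\eps^2)$ over a cell. By condition (d) and Lemmas~\ref{lem:packet} and~\ref{lem:error},
\[
K\ge\liminf_{\eps\to0}d\big(u(s_*/\eps),\phi\big)\ge\Big(\frac{2\rho}X\Big)^{1/2}\frac{|a_*|}{1-s_*}\,\big\|\Pi(e^{i\xi_{j_*}x}w_{j_*})\big\| .
\]
The last norm is nonzero by \eqref{Piinj}. Letting $s_*\to1$ gives a contradiction. \qed

\section{Proof of Theorem~\ref{th:long}}\label{sec:prooflong}

As $h\to0$, $\phi\to Q$ in $C^2_{\rm loc}$. There are $x_0,\gamma>0$, independent of $h$, such that $\phi$ is small and positive on $[x_0,X/2]$, with $\phi''\ge\gamma^2\phi$ there. Since $\phi'(X/2)=0$, comparison with $\cosh\gamma(X/2-x)$ and \eqref{profile} give
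\begin{equation}\label{tails}
|\phi|+|\phi'|+|\phi''|\le Ce^{-\gamma|x|},\qquad |x|\le X/2 .
\end{equation}

\subsection{Expansion of the action}

For $p$ near $(0,0,c)$, let $b=-\mu/c+\cO(\mu^2)$ be the critical point of $R$ near $0$, and let
\[
h=-R(b;p)=-E+\frac{\mu^2}{2c}+\cO(\mu^3),\qquad \alpha=\sqrt{c-f'(b)} .
\]
Expansions of $\Theta''$ in this limit can be found in \cite{BMR20}. We need one more derivative.

\begin{lemma}\label{lem:log}
We have $\Theta=\Theta_0+g\log g$, where $\Theta_0$ is $C^3$ up to $h=0$, and $g/h$ is a smooth function of $p$ which equals $1/\alpha$ when $h=0$.
\end{lemma}
\begin{proof}
Near $u=b$, take a Morse coordinate $y$ such that $R=y^2/2-h$. Up to a smooth function of $p$, the action is $2\int_{\sqrt{2h}}^{y_0}\sqrt{y^2-2h}\,a(y)\,dy$, where $a=du/dy$ is smooth in $(y,\mu,c)$ and $a(0)=1/\alpha$. Expand $a$ in powers of $y$, with a remainder $\tilde a=\cO(y^8)$. Odd powers contribute smooth functions. The power $y^{2n}$ contributes a smooth function plus a multiple of $h^{n+1}\log h$, and the multiple is $1$ when $n=0$. With $\tau=y^2-2h$, the remainder contributes
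\[
\int_0^{y_0^2-2h}\sqrt\tau\;\frac{\tilde a(\sqrt{\tau+2h})}{\sqrt{\tau+2h}}\,d\tau,
\]
which is $C^3$. Thus $\Theta-g\log h$ is $C^3$ for a suitable $g$, and $g\log(g/h)$ is smooth.
\end{proof}

We now evaluate at $p=(-h,0,c)$, where $\alpha=\sqrt c$. Since $g$ and $g_\mu$ vanish on the line $E=\mu=0$,
\begin{equation}\label{gsmall}
\partial_c^ng=\cO(h),\qquad \partial_c^ng_\mu=\cO(h),\qquad n\ge0 .
\end{equation}
Up to $\cO(h)$, we also have
\[
g_E=-\frac1\alpha,\qquad g_{E\mu}=\frac{f''(0)}{2c\alpha^3},\qquad g_{Ec}=\frac1{2\alpha^3},\qquad g_{\mu\mu}=\frac1{c\alpha}.
\]
From $X=\Theta_E$ we get $\log g=-\alpha X+\cO(1)$. By \eqref{action} and \eqref{tails}, $\partial_\mu\Theta_0=\int Q$ and $\partial_c\Theta_0=\frac12\int Q^2$ on the line $E=\mu=0$. It follows that
\begin{equation}\label{hessian}
\begin{aligned}
\Theta_{EE}&=\frac1{\alpha h}+\cO(X),&\quad \Theta_{E\mu}&=-\frac{f''(0)X}{2c^2}+\cO(1),&\quad \Theta_{Ec}&=-\frac X{2c}+\cO(1),\\
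\Theta_{\mu\mu}&=-\frac Xc+\cO(1),& \Theta_{\mu c}&=M_c+o(1),& \Theta_{cc}&=M+o(1).
\end{aligned}
\end{equation}
The eigenvectors $r=(r^E,r^\mu,r^c)$ of $S\Theta''$ are the null vectors of
\[
\Theta''-\sigma S=\begin{pmatrix}\Theta_{EE}&\Theta_{E\mu}&\Theta_{Ec}+\sigma\\ \Theta_{E\mu}&\Theta_{\mu\mu}-\sigma&\Theta_{\mu c}\\ \Theta_{Ec}+\sigma&\Theta_{\mu c}&\Theta_{cc}\end{pmatrix}.
\]
The determinant of this matrix is
$\sigma^3+\Theta_{EE}\big((\Theta_{\mu\mu}-\sigma)\Theta_{cc}-\Theta_{\mu c}^2\big)+\cO(X|\sigma|^2+X^3)$.
By the intermediate value theorem, it has the three real zeros
\begin{equation}\label{sigmas}
\sigma_{1,2}=\pm\Big(\frac M{\alpha h}\Big)^{1/2}(1+o(1)),\qquad \sigma_3=-\frac Xc+\cO(1).
\end{equation}
Thus Hypothesis~\ref{hyp:distinct} holds. For $j=1,2$, we set $r_j^c=1$ and solve the last two rows to get
\[
r_j^E=-\frac M{\sigma_j}(1+o(1)),\qquad r_j^\mu=\cO(h^{1/2}),\qquad\text{so that}\quad r_1^Er_2^E=-\alpha hM(1+o(1)).
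\]
For $j=3$, we set $r_3^\mu=1$ and solve the first and third rows to get
\[
r_3^c=-\frac{M_c}M+o(1),\qquad r_3^E=\frac{\alpha hX}{2c^2M}\big(f''(0)M-3cM_c+o(1)\big).
\]

By Lemma~\ref{lem:log},
\[
\Theta'''(r_1,r_2,r_3)=-\frac{g'(r_1)g'(r_2)g'(r_3)}{g^2}+\frac1g\sum_{\rm cyclic}g'(r_j)g''(r_k,r_l)+(\log g)\,g'''(r_1,r_2,r_3)+\cO(1).
\]
By \eqref{gsmall}, $g'(r_j)=-r_j^E/\alpha+\cO(h)$. Since $r_1$ and $r_2$ equal $(0,0,1)+\cO(h^{1/2})$ and $r_3^E=\cO(hX)$, \eqref{gsmall} also shows that the factors $g''(r_k,r_l)$ and $g'''(r_1,r_2,r_3)$ are $\cO(h^{1/2})$. The second and third terms are therefore $\cO(1)$, and
\[
\Theta'''(r_1,r_2,r_3)=\frac{r_1^Er_2^Er_3^E}{\alpha h^2}+\cO(1).
\]
This is \eqref{longcubic}. Together with Theorem~\ref{th:criterion}, it proves part (i).

\subsection{Interaction eigenvalues}

We show that $\phi$ has a Krein splitting. As in \cite{PS}, the approximate eigenfunctions are built from $Q'$ and $\partial_cQ$. We carry out the reduction with a Schur complement, in the manner of the Krein matrix \cite{Kap}. All estimates below are uniform in $0<|\xi|\le\ell/2$ as $h\to0$.

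Fix a smooth, real, $1$-periodic function $\vartheta_0$ with $\vartheta_0(x)=x$ for $|x|\le1/4$. Let $\vartheta=X\vartheta_0(\cdot/X)$ and $\eta=1-\vartheta'$, and define
\[
\Phi=e^{-i\xi\vartheta}\phi,\qquad \Psi=iD_\xi\Phi=e^{-i\xi\vartheta}(\phi'+i\xi\eta\phi).
\]
Since $\eta=0$ for $|x|\le X/4$ and $L\phi'=0$, it follows from \eqref{tails} that $\|\Psi\|\to\|Q'\|_{L^2}$ and
\begin{equation}\label{test}
\|L_\xi\Psi\|=o(\xi),\qquad \ip{L_\xi\Psi}\Psi=o(\xi^2),\qquad B_\xi\Psi=i\xi\Phi,\qquad \ip\Phi\Psi=o(\xi).
\end{equation}
For the second estimate, note that $\ip{L_\xi\Psi}\Psi$ is an even polynomial in $\xi$ which vanishes at $0$ and whose coefficients are $o(1)$.

The operator $L_Q=-\partial_x^2+c-f'(Q)$ on $\R$ has one negative eigenvalue and a simple kernel, and the rest of its spectrum is positive and bounded away from $0$. By Dirichlet--Neumann bracketing on $[-X/2,X/2]$, the first eigenvalue of $L_\xi$ is negative and bounded away from $0$, the second is $o(1)$, and the third is positive and bounded away from $0$. Let $P_\perp$ be the orthogonal projection onto $\{\Psi\}^\perp$, and let $T_\perp(v)$ be the compression of $T(v)=L_\xi+vB_\xi$ to this subspace. By \eqref{test}, $L_\xi$ differs from $0\oplus T_\perp(0)$ by $o(1)$ in norm. Hence $T_\perp(0)$ has exactly one negative eigenvalue, and $T_\perp(v)^{-1}$ is uniformly bounded for $|v|\le v_0$ if $v_0$ is small.

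Next, $L_Q\partial_cQ=-Q$. The function $G=e^{-i\xi x}\zeta(8x/X)\partial_cQ$, extended periodically, is orthogonal to $\Psi$ by parity, and $L_\xi G=-\Phi+o(1)$. Therefore
\[
\ip{T_\perp(0)^{-1}P_\perp\Phi}\Phi=-\ip G\Phi+o(1)=-M+o(1).
\]
For complex $|v|\le v_0$, the operator $T(v)$ has a kernel exactly when the analytic function
\[
\Sigma(v)=\ip{T(v)\Psi}\Psi-\ip{T_\perp(v)^{-1}P_\perp T(v)\Psi}{T(\overline v)\Psi}
\]
vanishes. By \eqref{test},
\[
\xi^{-2}\Sigma(v)=Mv^2+\cO(|v|^3)+o(1).
\]

Fix $v_0$ small, and then take $h$ small. By Rouch\'e's theorem, $\Sigma$ has exactly two zeros in $|v|<v_0$, and $\Sigma(\pm v_0)>0$. Since $L_\xi$ has two negative eigenvalues and $T_\perp(0)$ has one, $\Sigma(0)<0$. The zeros are thus real, simple, of opposite signs, and continuous in $\xi$. At a zero $v$, the kernel is spanned by $w=\Psi-T_\perp(v)^{-1}P_\perp T(v)\Psi$, and $\Sigma'(v)=\ip{B_\xi w}w$. Hence
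\[
\ip{L_\xi w}w=-v\Sigma'(v)<0 .
\]

It remains to include $\xi=0$, with $h$ fixed. By \eqref{sigmas}, the speeds $v_{1,2}=X/\sigma_{1,2}$ have opposite signs and lie in $|v|<v_0$. For small $\xi$, the two zeros of $\Sigma$ are therefore the branches $v_{1,2}(\xi)$ of Lemma~\ref{lem:block}. The limiting energies $\fl_0(Z[r_j])=-\Theta''(r_j,r_j)$ are nonzero, so they are negative. Thus $\phi$ has a Krein splitting.

Lemma~\ref{lem:form} now gives the bound on $e^{tA}$. Since \eqref{flipped} is positive and conserved, the eigenvalues of $A_\xi$ are imaginary for $0<|\xi|\le\ell/2$, and by continuity also for $\xi=0$. This proves part (ii). \qed

\section{Proof of Theorem~\ref{th:generic}}\label{sec:proofgeneric}

When $f$ is analytic, so is $\Theta$. Let $T=S\Theta''$, and let $\Delta_0$ be the antisymmetrization of the trilinear form $\Theta'''(\cdot,T\cdot,T^2\cdot)$, evaluated on the standard basis of $\R^3$. Under Hypothesis~\ref{hyp:distinct}, evaluation on the basis $(r_1,r_2,r_3)$ shows that $\Delta_0$ is a nonzero multiple of
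\[
\Theta'''(r_1,r_2,r_3)\prod_{j<k}(\sigma_k-\sigma_j).
\]
Let $\Delta$ be the product of $\Delta_0$, $\det T$, and the discriminant of the characteristic polynomial of $T$. Then $\Delta$ is analytic on the connected set \eqref{family}, and $\Delta\ne0$ exactly when Hypotheses~\ref{hyp:distinct} and~\ref{hyp:cubic} hold. By Theorem~\ref{th:criterion}, it suffices to find one wave with $\Delta\ne0$.

We may replace $u$ by $\pm(u-b)$ and add a quadratic polynomial to $F$. These operations leave $\Theta$ unchanged. They act on $p$ by affine maps whose linear parts preserve the discriminant $\mu^2-2Ec$, which is the quadratic form of $S$. Hence they preserve both hypotheses. Since $f''\not\equiv0$, we may assume that $F(0)=f(0)=f'(0)=0$ and $f''(0)>0$.

The function $\nu(u)=2F(u)/u^2$ has $\nu(0)=0$ and $\nu'(0)>0$, so it has a local analytic inverse $u(\nu)$. For small $c>0$, there is a solitary wave with $(Q')^2=Q^2(c-\nu(Q))$. In terms of the Abel transform $\mathcal I[g](c)=2\int_0^cg(\nu)(c-\nu)^{-1/2}d\nu$,
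\[
\int_\R Q=\mathcal I[u'],\qquad \int_\R Q^2=\mathcal I[uu'] .
\]
We have $c\,\partial_c\mathcal I[g]=\mathcal I[\nu g'+g/2]$, and $\partial_c\mathcal I[g]=\mathcal I[g']$ if $g(0)=0$. It follows that $M=\frac12\mathcal I[(uu')']$, which is positive for small $c$, and that
\[
3cM_c-f''(0)M=\tfrac12\mathcal I[H'],\qquad H=6\nu u'-3u-f''(0)uu' .
\]
Suppose that this vanishes for all small $c$. The analytic function $H'$ then has no nonzero Taylor coefficient, and $H(0)=0$, so $H\equiv0$. Dividing by $u'$ and returning to the variable $u$, we obtain
\[
6\nu(u)-3u\,\nu'(u)=f''(0)u .
\]
The Taylor coefficients $\nu_n$ of $\nu$ therefore satisfy $(6-3n)\nu_n=0$ for $n\ge2$. Thus $\nu$ is a polynomial of degree at most two, and $f$ is a polynomial of degree at most three, contrary to assumption. Hence there is a speed $c$ for which Hypothesis~\ref{hyp:soliton} holds and $3cM_c\ne f''(0)M$. By Theorem~\ref{th:long}(i), $\Delta\ne0$ at $\phi_h$ for small $h$. \qed

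\section{Conclusions}\label{sec:conclusions}

We have shown that a periodic gKdV wave is unstable to localized perturbations whenever the eigenvalues of $S\Theta''$ are distinct and nonzero and the coefficient $\Theta'''(r_1,r_2,r_3)$ does not vanish. Among analytic nonlinearities, only those which give a linear or integrable equation can have a set of stable periodic waves of positive measure. Near a stable solitary wave, the instability occurs even though the linearized flow is bounded modulo phase. In contrast with the parabolic theory, linear information alone therefore does not give nonlinear space-modulated stability for Hamiltonian equations.

Several questions remain. Theorem~\ref{th:generic} says nothing about the waves with $\Delta=0$. For many of them, a higher order term in the expansion of $\Gamma$ along the arc \eqref{arc} may serve in place of Hypothesis~\ref{hyp:cubic}. We follow the resonant triad only over a finite, though arbitrarily large, amplification. Following it until its amplitude is of order one would give instability in $L^\infty$. Finally, a packet of amplitude $\eps$ is expected to need a length of at least order $1/\eps$ if its three components are to interact before they separate. This suggests that $L^1$ is the critical space. Our results leave open whether spectrally stable waves are stable under perturbations which are small in $L^1\cap H^k$ or in weighted spaces.

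\end{document}
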